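\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{specialthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tc}{\mathcal{T}}
\newcommand{\chains}{\mathrm{C}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\nn}{\mathfrak{n}}

\begin{document}

\title[Torsion cochain algebras and free actions]{Torsion cochain algebras and free actions on products of odd spheres}
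\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An action of $G=(\Z/p)^r$ on a finite complex is free exactly when the cochains on its Borel construction form a torsion module over the cochains on $\B G$. The rank conjecture predicts that for a product of $k$ spheres this forces $r\le k$. We prove the conjecture for products of odd spheres whenever $p>4c$, where $c$ is the number of \emph{distinct} dimensions among the spheres. There is no restriction on the number of spheres, on the size of their dimensions, or on the action on homology. The result follows from a principal ideal theorem for cochain algebras, proved by filtering the cochains so that Steenrod operations give no obstructions. We also obtain a fixed point theorem for non-free actions.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $\F$ be the field with $p$ elements and let $G$ be a compact Lie group. Denote by $R$ the cochain algebra $\chains^*(\B G;\F)$ and by $\tc$ the class of $H^*(\B G)$-modules that are power torsion for the augmentation ideal. Every $R$-module $M$ lies in a triangle
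\[ \mathrm{Cell}_\tc M \to M \to \mathrm{Null}_\tc M, \]
and the spectral sequences of Greenlees~\cite{Greenlees} and Shamir~\cite{Shamir} compute the outer terms from the homotopy of $M$. The basic examples are the algebras $M=\chains^*(X_{hG};\F)$, where $X$ is a $G$-space. When $G=(\Z/p)^r$ and $X$ is a finite $G$-complex, $\mathrm{Null}_\tc M$ vanishes if and only if the action is free.

Usually one knows the cohomology of $X$ and not that of $X_{hG}$, so it is natural to ask when the former prevents the nullification from vanishing. For products of spheres, the simplest of the elliptic spaces considered in~\cite{Shamir}, this is an old problem. The \emph{rank conjecture} asserts that if $(\Z/p)^r$ acts freely on a product of $k$ spheres, then $r\le k$.

Heller~\cite{Heller} proved the conjecture for two spheres. For spheres of a single dimension it was proved by Carlsson~\cite{Carlsson} when the action on homology is trivial, and Adem and Browder~\cite{AB} removed this assumption for odd $p$. Hanke~\cite{Hanke} proved it when $p>3\dim X$, and Okutan and Yal\c{c}{\i}n~\cite{OY} when the dimensions are large compared with their differences. VandeBogert~\cite{VdB} has recently settled the case $p=2$. For odd $p$ he announces joint work with Walker, which gives $r\le k(p-1)/\log_2p$.

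Hanke's argument uses tame homotopy theory to obtain a strictly commutative model, and for this the prime has to grow with the number of spheres and with their dimensions. Our first result needs neither.

\begin{specialthm}\label{thm:rank}
Let $X$ be a finite-dimensional CW complex homotopy equivalent to $S^{n_1}\times\cdots\times S^{n_k}$, where the $n_i$ are odd and take $c$ distinct values. Let $p>4c$ be a prime. If $(\Z/p)^r$ acts freely and cellularly on $X$, then $r\le k$.
\end{specialthm}

The bound is attained by the product of the linear actions. Theorem~\ref{thm:rank} covers $(S^m)^a\times(S^n)^b$ for all odd $m,n$, all $a,b$ and all $p\ge 11$. It also covers every product of $k$ odd spheres when $p>4k$, and it contains Hanke's theorem for odd spheres. It is the free case of the following result.

\begin{specialthm}\label{thm:orbit}
Let $G$ be an elementary abelian $p$-group and let $X$ be a finite-dimensional $G$-CW complex. Suppose that $H^*(X;\Z_{(p)})$ is an exterior algebra on $k\ge1$ generators which lie in $c$ distinct odd degrees, and that $p>4c$. Then some orbit has at most $p^k$ points.
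\end{specialthm}

Behind both theorems is a version of Krull's principal ideal theorem: each odd generator of the fibre lowers the dimension by at most one.

\begin{specialthm}\label{thm:krull}
Let $G$ be a compact Lie group of $p$-rank $r$ and let $X\to Y\to \B G$ be a fibration in which $\pi_0G$ acts trivially on $H^*(X;\F)$. Suppose that $H^*(X;\F)$ is an exterior algebra on $k\ge1$ generators which lie in $c$ distinct odd degrees, and that $p>4c$. Then the image of $H^*(\B G;\F)\to H^*(Y;\F)$ has Krull dimension at least $r-k$. In particular, $\mathrm{Null}_\tc\,\chains^*(Y;\F)\ne0$ when $k<r$.
\end{specialthm}

We do not prove the whole rank conjecture. Even-dimensional spheres, and odd primes below $4c$, are not covered.

The guide for the proof is the rational argument for torus actions, due to Allday and Halperin~\cite{AH}. There the differential of each odd generator has a constant term, which is a polynomial, and over the common zeros of these $k$ polynomials all the generators can be sent to zero. Modulo $p$ this fails, since Steenrod operations on the generators can have constant terms too. We therefore filter the cochains, and define the \emph{index} of a class to be its degree minus its filtration. One polynomial class of the base receives index $0$ and the odd generators receive index a little below $1$. The relations that account for Steenrod operations then have negative index, and they impose no conditions. Quadratic terms in the differential force the indices of some generators down. These terms behave like the bracket of a nilpotent Lie algebra, and filtering along its lower central series keeps the loss linear in $c$.

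Two further ideas are borrowed. The points at which we work are modelled on Carlson's shifted cyclic subgroups~\cite{Carlson}, and a nontrivial action on homology is handled by the method of Adem and Browder~\cite{AB}. The spectral sequences of~\cite{Greenlees, Shamir} motivate the question but are not used in the proof.

\subsection*{Organization of this paper}
Section~\ref{sec:filtered} collects elementary facts on filtered modules, and Section~\ref{sec:indec} estimates the derived indecomposables of a Koszul algebra. The cochains of the group are filtered in Section~\ref{sec:base}. Filtered models for the Borel construction are defined and compared in Section~\ref{sec:models} and constructed in Section~\ref{sec:construction}. The three theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:application} applies them to Lie groups and Stiefel manifolds.

\subsection*{Setting, conventions and notation}
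Grading is cohomological, so $\Sigma$ lowers degrees by one. Cohomology of spaces has coefficients in $\F$ unless others are shown. We work in derived $\infty$-categories, and a \emph{commutative algebra} is an $E_\infty$-algebra in the sense of~\cite{Lurie}. Tensor products, pushouts and pullbacks are derived, and $M/M'$ denotes the cone of a map $M'\to M$.

We fix $c\ge1$ and a prime $p>4c$, and set
\[ \beta=\frac{2}{p(p-1)},\qquad \alpha=(p-1)\beta,\qquad \gamma=p\beta. \]
Thus
\begin{equation}\label{eq:constants}
p\alpha=2,\qquad \alpha+\beta=\gamma,\qquad (p-1)\gamma=2,\qquad c\gamma\le\tfrac12 .
\end{equation}
The letter $\OO$ denotes a valuation ring containing $\F$, with fraction field $K$ and residue field $\kappa$. The case $\OO=K=\kappa$ is allowed.

\section{Filtered modules and staged algebras}\label{sec:filtered}

A \emph{filtered module} is a diagram $M(0)\to M(\beta)\to M(2\beta)\to\cdots$ in the derived category of $\OO$. Note that every natural number is a multiple of $\beta$. We write $M(\infty)$ for the colimit and $\gr_aM=M(a)/M(a-\beta)$, with $M(-\beta)=0$. Filtered modules are symmetric monoidal under Day convolution, and the functors $M\mapsto M(\infty)$ and $\gr$ are symmetric monoidal and preserve colimits. An unfiltered module is regarded as a constant diagram. Denote by $\overline M$ the filtered module $a\mapsto M(\infty)/M(a)$.

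\begin{definition}
A \emph{class} of $M$ of degree $n$ and \emph{index} $n-a$ is a nonzero element of $H^n(\gr_aM)$. The \emph{cell} of degree $n$ and index $n-a$ is the filtered module which is zero below $a$ and equal to $\Sigma^{-n}\OO$ from $a$ on. A filtered module is \emph{built from} a collection of cells if it is a finite iterated extension of direct sums of these cells.
\end{definition}

\begin{lemma}\label{lem:null}
Let $L$ be built from a collection of cells. Suppose that for each of them, of degree $n$ and index $i$ say, $M$ has no class of degree $n$ and index less than $i$. Then every map $L\to\overline M$ is null.
\end{lemma}
\begin{proof}
It suffices to treat one cell. The group of maps is then $H^n(M(\infty)/M(n-i))$, which vanishes because $H^n(\gr_aM)=0$ for all $a>n-i$.
\end{proof}

Matrices over a valuation ring have Smith normal forms. Hence a perfect complex over $\OO$ is a finite sum of shifts of $\OO$ and of complexes $\OO\xrightarrow{\pi}\OO$, with $\pi$ a nonzero nonunit. We call these its \emph{elementary summands}. Inspecting them gives the next lemma.

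\begin{lemma}\label{lem:val}
If $C$ is a perfect complex over $\OO$ and $H^n(\kappa\otimes C)=0$, then $H^n(C)=0$ and $H^{n+1}(C)$ is torsion-free. \qed
\end{lemma}

A second filtration will record the degree in the fibre. A \emph{staged module} is a sequence $M_0\to M_1\to\cdots$ of filtered modules, and $\Gr_dM=M_d/M_{d-1}$. We again use Day convolution. The functor $\Gr$ is symmetric monoidal, and its right adjoint regards a graded object as a staged one with zero transition maps.

Let $A$ be a staged commutative algebra, let $L$ be a filtered $A_0$-module, and let $\Sigma^{-1}L\to A_d$ be an $A_0$-module map with $d\ge1$. Form the free commutative $A_0$-algebra on $\Sigma^{-1}L$ placed in stage $d$, and let $A'$ be the pushout of its map to $A$ along its augmentation. We say that $A'$ is obtained by \emph{attaching $L$ in stage $d$}. Symmetric powers of $L$ beyond the first start in stage $2d$. So $A'_e=A_e$ for $e<d$, and $A'_d$ is the cone of $\Sigma^{-1}L\to A_d$. An extension of an algebra map $A\to B$ to $A'$ is the same as a null-homotopy of $\Sigma^{-1}L\to B_d$.

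\section{Indecomposables of a Koszul algebra}\label{sec:indec}

Let $B=\bigoplus_{d\ge0}B_d$ be a graded commutative algebra. Write $Q(B)$ for its derived indecomposables over $B_0$, that is, its topological Andr\'e--Quillen homology~\cite{Basterra}. As a functor on augmented $B_0$-algebras, $Q$ preserves colimits, commutes with base change, and takes the free algebra on $M$ to $M$. It is the realization of the bar construction whose $n$-th term is obtained by applying $M\mapsto\bigoplus_{\ell\ge1}(M^{\otimes\ell})_{h\Sigma_\ell}$ to $B_{>0}$ a total of $n$ times. In grading $d$ this term is the sum of $B_d$ and a functor of $B_1,\dots,B_{d-1}$. This proves the following.

\begin{lemma}\label{lem:Q}
Let $B\to B'$ be a map of graded commutative algebras which is an equivalence in gradings less than $d$, where $d\ge1$. Then so is $Q(B)\to Q(B')$, and $B'_d/B_d\simeq Q(B')_d/Q(B)_d$. \qed
\end{lemma}

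\begin{definition}
Let $e$ be odd and $1\le j\le c$. A \emph{generating complex} of degree $e$ and width $j$ is a complex $V_e$ of finitely generated free $\OO$-modules in degrees $e$ and $e+1$, filtered by subcomplexes, with the following property. The filtration is defined by a basis, and every basis element has filtration $e-1+w$ for some $w$ with $\gamma\le w\le j\gamma$.
\end{definition}

So an odd basis element has index $1-w$ and an even one has index $2-w$. For a finite sum $V=\bigoplus V_e$ of generating complexes, let $\Lambda V$ be the strict free graded-commutative dga on $V$. It is a Koszul complex. We give it the product filtration, and grade it by placing $V_e$ in grading $e$.

\begin{proposition}\label{pro:cells}
There is a splitting $Q(\Lambda V)=V\oplus N$ in which each $N_d$ is built from cells of the following two kinds:
\begin{enumerate}
\item cells of index at most $-1$;
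\item cells of even degree and index at most $-\gamma$.
\end{enumerate}
If $\OO$ is a field and all classes of $V$ have odd degree, then only the first kind is needed.
\end{proposition}
\begin{proof}
The algebra $\Lambda V$ is also graded by word length. The part of $Q(\Lambda V)$ of word length one is $V$, and we let $N$ be the rest.

Consider first a polynomial algebra $\F[y]$, where $y$ has even degree $m$ and index $2-w$ with $w\ge\gamma$. The map from the free commutative algebra on $y$ is an equivalence in word lengths less than $p$. Hence the part $Q_\ell$ of $Q(\F[y])$ of word length $\ell$ vanishes for $1<\ell<p$. The suspension of an augmented algebra $B$ is $\F\otimes_B\F$. The double suspension of $\F[y]$ has one-dimensional cohomology in word length $\ell$, lying in degree $\ell(m-2)$. Tensor products and colimits preserve upper bounds on degrees, so the bar construction shows that $\Sigma^2Q_\ell$ lies in degrees at most $\ell(m-2)$. Now $Q_\ell$ is concentrated in filtration $\ell(m-2+w)$. For $\ell\ge p$ it is therefore a sum of cells of degree $\ell(m-2)+2-i$, with $i\ge0$, and of index
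\[ 2-i-\ell w\le 2-i-p\gamma=-\gamma-i. \]
These are of the second kind if $i=0$ and of the first kind otherwise.

In general, let $V^{\mathrm{ev}}$ be the even part of $V$ and let $Y$ be the odd part with its degrees raised by one. The differential is a map $Y\to V^{\mathrm{ev}}$, and $\Lambda V\simeq\OO[V^{\mathrm{ev}}]\otimes_{\OO[Y]}\OO$. Both polynomial algebras are tensor products of algebras $\OO\otimes\F[y]$ as above. Since $Q$ preserves pushouts, $N_d$ is built from the cells found for $V^{\mathrm{ev}}$ and the suspensions of those found for $Y$. The latter are of the first kind.

Under the last hypothesis the differential of $\gr V$ is onto the even part. Replacing $V$ by the kernel of its differential then changes $\Lambda V$ by an equivalence, so we may assume $V^{\mathrm{ev}}=0$.
\end{proof}

\section{Filtering the cochains of an elementary abelian group}\label{sec:base}

From here through Theorem~\ref{thm:main}, $G=(\Z/p)^r$. Let $Z$ be another group of order $p$. Write $\xi_1,\dots,\xi_r$ and $\xi_0$ for the coordinate functions on $G$ and on $Z$. The polynomial
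\[ b(\xi,\xi')=\sum_{0<i<p}\frac1p\binom pi\xi^i\xi'^{\,p-i} \]
is a cocycle generating $H^2(\B\Z/p)$. The classes $t_i=[b(\xi_i,\xi_i')]$ generate the usual polynomial subalgebra $\F[t]=\F[t_1,\dots,t_r]$ of $H^*(\B G)$.

Fix a point $\tau=(\tau_1,\dots,\tau_r)\in\OO^r$. In the Hopf algebra $\mathcal H$ of functions $G\times Z\to\OO$, put $\eta_i=\xi_i-\tau_i\xi_0$. The elements $\xi_0$ and $\eta_i$ are primitive and satisfy
\[ \xi_0^p=\xi_0,\qquad \eta_i^p=\eta_i+(\tau_i-\tau_i^p)\xi_0 . \]
Give $\xi_0$ filtration $\alpha$ and each $\eta_i$ filtration $\beta$. Because $p\beta>\alpha$, both relations lower filtration. The monomials with exponents less than $p$ form a basis, $\mathcal H$ is a filtered Hopf algebra, and $\gr\mathcal H=\OO[\xi_0,\eta_1,\dots,\eta_r]/(\xi_0^p,\eta_i^p)$ with primitive generators.

\begin{definition}
Let $S$ be the totalization of the filtered cosimplicial ring $\mathcal H^{\otimes\bullet}$. It is a filtered commutative algebra, and it depends on $\tau$.
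\end{definition}

Each $S(a)$ is computed by normalized cochains, which form a finite complex of finitely generated free modules. So $S$ commutes with base change, and $S(\infty)=\chains^*(\B G\times \B Z;\OO)$. The standard calculation of the cobar complex of $\F[\xi]/(\xi^p)$ gives
\[ H^*(\gr S)=\OO[u,\theta_1,\dots,\theta_r]\otimes\Lambda(v,\sigma_1,\dots,\sigma_r), \]
where
\[
\begin{array}{c|cccc}
 & u=[b(\xi_0,\xi_0')] & \theta_i=[b(\eta_i,\eta_i')] & v=[\xi_0] & \sigma_i=[\eta_i]\\ \hline
\text{degree} & 2&2&1&1\\
\text{index} & 0&2-\gamma&1-\alpha&1-\beta
\end{array}
\]
By~\eqref{eq:constants} we obtain the next lemma.

\begin{lemma}\label{lem:base}
The part of $H^*(\gr S)$ of index zero is $\OO[u]$. All other even classes have index at least $2-\gamma$, and all odd classes have index at least $1-\gamma$. \qed
\end{lemma}

\begin{definition}
A filtered $S$-module $M$ with a map $S\to M$ is \emph{positive} if it has no classes of negative index and $H^*(\gr S)\to H^*(\gr M)$ is bijective in index zero. For such $M$ define
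\[ \eps_M:H^{2m}(M(\infty))\cong H^{2m}(M(2m))\longrightarrow H^{2m}(\gr_{2m}M)=\OO\cdot u^m\cong\OO, \]
and let $\eps_M$ be zero in odd degrees.
\end{definition}

The functional $\eps$ is natural for maps of positive modules under $S$, and for base change. It vanishes on $y\in H^{2m}(M(\infty))$ if and only if $y$ lifts to $M(a)$ for some $a<2m$. On $S$ itself it is multiplicative. The cocycle $b(\xi_i,\xi'_i)$ equals $\tau_i^pb(\xi_0,\xi_0')$ modulo lower filtration. Hence
\begin{equation}\label{eq:eps}
\eps_S(h(t))=h(\tau_1^p,\dots,\tau_r^p)=h(\tau)^p\qquad\text{for homogeneous } h\in\F[t].
\end{equation}

\section{Models of the Borel construction}\label{sec:models}

Let $X$ be a $G$-space such that $G$ acts trivially on $H^*(X)$. Assume $H^*(X)=\Lambda W$, where $W$ is finite-dimensional and lies in $c$ distinct odd degrees. Let $j(d)$ be the number of those degrees that are at most $d$. We let $Z$ act trivially on $X$.

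Truncating $\chains^*(X;\F)$ to degrees at most $d$, for $d\ge 0$, gives a staged commutative algebra in complexes with $(G\times Z)$-action. Take homotopy fixed points, extend scalars to $\OO$ and call the result $F$. This is an unfiltered staged commutative algebra with
\[ F_0=S(\infty),\qquad F_d=\OO\otimes\chains^*(X_{hG}\times \B Z;\F)\quad\text{for large } d. \]
Graded complexes with action whose $d$-th term is concentrated in degree $d$ form an ordinary category, closed under tensor products. A commutative algebra in that category is determined by its cohomology. Since the action on $H^*(X)$ is trivial, we get an equivalence of graded commutative $S(\infty)$-algebras $\Gr F\simeq S(\infty)\otimes\Lambda W$. Denote by
\[ \partial:H^d(X)\subseteq H^d(\Gr_dF)\to H^{d+1}(F_{d-1}) \]
the boundary map. Our aim is to make every $F_d$ into a positive module.

A \emph{system of generators through $d$} consists of a generating complex $V_e$ of degree $e$ and width $j(e)$, for each $e\le d$ with $W_e\ne0$, together with an isomorphism $H^*(V_e(\infty))\cong\OO\otimes W_e$. We require all classes of $K\otimes V_e$ to have degree $e$. Put $V_e=0$ if $W_e=0$, and $\Lambda^d=\Lambda(\bigoplus_{e\le d}V_e)$. The inclusion of $\OO\otimes\Lambda(W_{\le d})$ in $\Lambda^d(\infty)$ is a quasi-isomorphism, so there is a map $S\otimes\Lambda^d\to\Gr F$. Let $P^d$ be the staged commutative $S$-algebra
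\[ P^d=F\times_{\Gr F}(S\otimes\Lambda^d). \]
A map $A\to P^d$ amounts to compatible maps $A(\infty)\to F$ and $\Gr A\to S\otimes\Lambda^d$.

\begin{definition}
A \emph{$d$-model} over $(\OO,\tau)$ consists of a system of generators through $d$, a sequence of staged commutative algebras $S=A^0\to\cdots\to A^d$, and compatible $S$-algebra maps $A^e\to P^e$. For $1\le e\le d$ we require that:
\begin{enumerate}
\item[(M1)] $A^e$ is obtained from $A^{e-1}$ by attaching a module $L_e$ in stage $e$;
\item[(M2)] $\Gr_eA^e\to S\otimes\Lambda^e_e$ is an equivalence;
\item[(M3)] every odd class of $\kappa\otimes A^e_e$ has index at least $1-\gamma$.
\end{enumerate}
We write $A=A^d$, so that $A_e=A^e_e$ for $e\le d$.
\end{definition}

Here are the immediate consequences, for $e\le d$. By (M2) and induction, $A_e(\infty)\simeq F_e$ and each $A_e(a)$ is perfect. By Lemma~\ref{lem:val}, (M3) also holds for $A_e$ and $K\otimes A_e$. So a model over $\OO$ gives a model over $K$, and over any extension of $K$. Applying $Q\circ\Gr$ to (M1) and using Lemma~\ref{lem:Q} gives
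\begin{equation}\label{eq:cells}
L_e\simeq Q(\Gr A)_e\simeq S\otimes(V_e\oplus N_e).
\end{equation}

After base change to $K$ or $\kappa$, the cohomology of $\gr\Gr A$ is, through stage $d$, the free graded-commutative algebra on $u,v,\sigma_i,\theta_i$ and a basis of classes of the $V_e$. Give $u$ \emph{size} $0$, the odd generators size $1$ and the other even generators size $2$, and extend additively to monomials. Size and degree have the same parity. Since $c\gamma\le\frac12$,
\begin{equation}\label{eq:size}
\text{a monomial of size $s$ has index at least $s/2$.}
\end{equation}
It follows, using Lemma~\ref{lem:val}, that $A_e$, $K\otimes A_e$ and $\kappa\otimes A_e$ are positive.

Models over a field have the following universal property.

\begin{lemma}\label{lem:universal}
Let $A$ be a $d$-model over a field and let $\psi:F\to F'$ be a map of unfiltered staged commutative $S(\infty)$-algebras. Let $B\to F'$ be a map of staged commutative $S$-algebras. Suppose that for $e\le d$ the map $B_e(\infty)\to F'_e$ is an equivalence, $B_e$ is positive, and the odd classes of $B_e$ have index at least $1-\gamma$. Then $A\to F\to F'$ lifts to $B$. In particular $\eps_{B_d}\circ\psi=\eps_{A_d}$.
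\end{lemma}
\begin{proof}
The obstruction to extending a lift from $A^{e-1}$ to $A^e$ is an $S$-module map $L_e\to\overline{B_e}$. By~\eqref{eq:cells} this is a map $V_e\oplus N_e\to\overline{B_e}$. Over a field, $V_e$ is built from odd cells of index at most $1-\gamma$, and $N_e$ is built from cells of index at most $-1$. So the obstruction is null by Lemma~\ref{lem:null}.
\end{proof}

The next lemma is what makes our bound linear in $c$. It imitates a familiar fact: if a graded Lie algebra is generated in weight one and vanishes above weight $j$, then its second cohomology vanishes above weight $j+1$.

\begin{lemma}\label{lem:quadratic}
Let $A$ be a $d$-model over a field and put $j=j(d)$. Then every even class of $A_d$ of positive index has index at least $2-(j+1)\gamma$.
\end{lemma}
\begin{proof}
Put $E=\gr A$, $T=\gr S$ and $U_e=H^*(\gr V_e)$. By (M1) and~\eqref{eq:cells}, the cotangent complex of $E$ over $T$ (see~\cite[\S7.3]{Lurie}) has a filtration by $E$-modules $0=\Omega^0\to\cdots\to\Omega^d$, in which $\Omega^e/\Omega^{e-1}$ is free on $U_e\oplus\gr N_e$ placed in stage $e$.

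We construct compatible maps $\Omega^e\to M^e$, where $M^0=0$ and $M^e/M^{e-1}$ is free on $U_e$ alone. Given $M^{e-1}$, push $\Omega^e$ out along $\Omega^{e-1}\to M^{e-1}$. The resulting attaching map $\Sigma^{-1}\gr N_e\to M^{e-1}_e$ has its source in indices at most $0$. Its target is an iterated extension of the $E_{e-i}\otimes U_i$ with $1\le i<e$, and so lies in positive indices. The attaching map is therefore null. Hence the free module on $\gr N_e$ splits off, and we let $M^e$ be the quotient.

Set $M=M^d$ and let $D:E\to M$ be the derivation so obtained. On the cohomology of $\Gr$ it induces an $H^*(T)$-linear derivation. For $x\in U_e$, the element $Dx$ projects to the corresponding generator of $M^e/M^{e-1}$. Thus, through stage $d$, $H^*(\Gr M)$ is the free $H^*(\Gr E)$-module on the $Dx$, where $x$ runs through a basis of $\bigoplus U_e$.

Now fix an even $n$ and a filtration $a$ with $0<n-a<2-(j+1)\gamma$. Consider the component in filtration $a$ of the map $D:E_d/T\to M_d$. By~\eqref{eq:size}, $H^n(\Gr_eE)$ is spanned, for $1\le e\le d$, by monomials $u^mvx$, $u^m\sigma_ix$ and $u^mxx'$. The derivation $D$ is injective on their span. Again by~\eqref{eq:size}, $H^{n-1}(\Gr_eM)$ is spanned by elements $u^mDx$, and these lie in the image of $D$. So the cone of $D$ has no cohomology in degree $n-1$, and
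\[ H^n(E_d/T)\to H^n(M_d) \]
is injective.

The module $M_d$ is an iterated extension of the $E_{d-e}\otimes U_e$. An even class here is a sum of products of an odd class of $A_{d-e}$ and an element of $U_e$. By (M3) its index is at least $(1-\gamma)+(1-j\gamma)$. Hence $H^n(M_d)=0$ in filtration $a$. Lemma~\ref{lem:base} gives $H^n(T)=0$ there too, and so $H^n(E_d)=0$.
\end{proof}

\section{Construction of the models}\label{sec:construction}

\begin{definition}
Given a $(d-1)$-model $A$, its \emph{obstruction} is the $\F$-linear map
\[ f_d=\eps_{A_{d-1}}\circ\partial:H^d(X)\to\OO . \]
\end{definition}

If $A$ extends to a $d$-model then $\eps$ extends to $H^*(F_d)$, and so $f_d=0$. We shall prove the converse. Until the end of Proposition~\ref{pro:extend}, $A$ is a $(d-1)$-model and $B=A_{d-1}$. The first step is to filter the new generators. Even basis elements are needed here only because the lower central series may jump at the closed point of $\OO$.

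\begin{lemma}\label{lem:generators}
Suppose that $W_d\ne0$ and $f_d=0$. Put $a_0=d-1+\gamma$. The system of generators can be extended by a complex $V_d$ which admits a filtered map $\lambda:V_d\to\Sigma B$ lifting $\partial|_{W_d}$, such that
\[ \lambda:H^d(\kappa\otimes\gr_aV_d)\to H^{d+1}(\kappa\otimes\gr_aB) \]
is injective for all $a>a_0$.
\end{lemma}
\begin{proof}
Note that $d$ is odd. By positivity and (M3),
\begin{equation}\label{eq:low}
H^n(\kappa\otimes\gr_aB)=0\qquad\text{for } n\le d \text{ and } a>a_0.
\end{equation}
Put $a_1=d-1+j(d)\gamma$, and let $a_1<a<d+1$. Then $H^{d+1}(\gr_aB)$ is torsion-free by~\eqref{eq:low} and Lemma~\ref{lem:val}. It vanishes over $K$ by Lemma~\ref{lem:quadratic}, since $j(d)=j(d-1)+1$. So it is zero. As $f_d=0$, it follows that $\partial|_{W_d}$ lifts to $H^{d+1}(B(a_1))$. For $a\ge a_1$ let $V_d(a)$ be $\OO\otimes W_d$ in degree $d$, mapping to $\Sigma B(a)$ by such a lift.

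We continue downwards. Let $a_0<a\le a_1$ and suppose that $V_d(a)\to\Sigma B(a)$ has been defined, where $V_d(a)$ is a finite free complex in degrees $d$ and $d+1$ whose cohomology over $K$ lies in degree $d$. Let
\[ C=V_d(a)\times_{\Sigma B(a)}\Sigma B(a-\beta), \]
which is the fibre of $V_d(a)\to\Sigma\gr_aB$. By~\eqref{eq:low}, $\kappa\otimes C$ has no cohomology below degree $d$. Write $C=C'\oplus C''$, where $C'$ collects the elementary summands starting in degree $d$ and $C''$ those starting in higher degrees. Set $V_d(a-\beta)=C'$. This satisfies the inductive hypothesis, and there is a triangle
\[ C''\to\gr_aV_d\to\Sigma\gr_aB . \]
The triangle gives the required injectivity, and it shows that $\kappa\otimes\gr_aV_d$ has no cohomology below degree $d$. Since $\gr_aV_d=V_d(a)/C'$, its cohomology lies in degrees $d$ and $d+1$ over $\kappa$, and in degree $d$ over $K$.

Finally put $V_d(a)=0$ for $a<a_0$. Every $\gr_aV_d$ is represented by a finite free complex in degrees $d$ and $d+1$, and vanishes unless $a_0\le a\le a_1$. Iterated mapping cones therefore represent $V_d$ by a generating complex of width $j(d)$.
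\end{proof}

Next we describe the obstruction to attaching a module. Let $\Lambda'$ be either $\Lambda^{d-1}$, or $\Lambda^d$ for some extension of the system of generators, and let $P'$ be the corresponding pullback. The map $A\to P'$ gives a map from the triangle $B\to A_d\to\Gr_dA$ to the triangle $F_{d-1}\to P'_d\to S\otimes\Lambda'_d$. Taking cones, we get a triangle
\begin{equation}\label{eq:obstruction}
\overline B\longrightarrow P'_d/A_d\longrightarrow L\xrightarrow{\ \omega\ }\Sigma\overline B,\qquad L=(S\otimes\Lambda'_d)/\Gr_dA .
\end{equation}
Nothing has been attached to $A$ in stage $d$, so $Q(\Gr A)_d=0$. Lemma~\ref{lem:Q} then gives
\[ L\simeq S\otimes Q(\Lambda')_d=S\otimes(V_d\oplus N_d), \]
where $V_d$ is absent if $\Lambda'=\Lambda^{d-1}$. By construction, the composite of $S\otimes\Lambda'_d\to L$ with $\omega$ is
\begin{equation}\label{eq:composite}
S\otimes\Lambda'_d\to\Gr_dF\to\Sigma F_{d-1}\to\Sigma\overline B .
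\end{equation}

\begin{lemma}\label{lem:N}
The map $\omega$ is null on $S\otimes N_d$. Moreover, $f_d$ vanishes on decomposable classes.
\end{lemma}
\begin{proof}
All classes of $\Sigma B$ have index at least $-1$, and by (M3) its even classes have index at least $-\gamma$. The first claim now follows from Proposition~\ref{pro:cells} and Lemma~\ref{lem:null}.

For the second take $\Lambda'=\Lambda^{d-1}$, so that~\eqref{eq:composite} is null. A decomposable $y\in H^d(X)$ is represented by a cocycle of degree $d$ in $\Lambda'_d$. This cocycle lies in filtration $d$, because all monomials have non-negative index. Hence $\partial y$ lifts to $B(d)$, and $\eps(\partial y)=0$.
\end{proof}

\begin{proposition}\label{pro:extend}
A $(d-1)$-model with $f_d=0$ extends to a $d$-model.
\end{proposition}
\begin{proof}
Take $V_d$ and $\lambda$ from Lemma~\ref{lem:generators}, or $V_d=0$ if $W_d=0$, and take $\Lambda'=\Lambda^d$. We have
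\[ P^d_d/B\simeq\Sigma B\times_{\Sigma F_{d-1}}(S\otimes\Lambda^d_d). \]
So $\lambda$ and the inclusion of $V_d$ define a map $V_d\to P^d_d/B\to P^d_d/A_d$. This splits~\eqref{eq:obstruction} over $S\otimes V_d$. Lemma~\ref{lem:N} splits it over $S\otimes N_d$.

The resulting section $L\to P_d^d/A_d$ is the same as a map $\Sigma^{-1}L\to A_d$ together with a null-homotopy in $P^d_d$. Attaching $L$ along this map produces $A^d\to P^d$ satisfying (M1) and (M2). By our choice of section, the boundary map $\Gr_dA^d\to\Sigma B$ restricts to $\lambda$ on $V_d$.

It remains to check (M3), and for this we work over $\kappa$. Suppose that $A^d_d$ has an odd class of index less than $1-\gamma$. Since $B$ has none, its image in $\Gr_dA^d$ is nonzero. By~\eqref{eq:size} the image is $u^mx$, where $x\in H^d(\gr_aV_d)$ and $a>a_0$. Its boundary $u^m\lambda(x)$ must vanish, whereas $\lambda(x)\ne0$.

We get a contradiction by showing that multiplication by $u$ is injective on the classes of $B$ of even degree $n\ge d+1$ and index less than $2$. An element of its kernel comes from the cohomology of the cone of $u$ on $\gr B$, in degree $n+1$ and index less than $1$. Filter this cone by stages. The cohomology of the graded pieces is spanned by the monomials not divisible by $u$. By~\eqref{eq:size}, such a monomial of odd degree and index less than $1$ is a single generator, and so has degree at most $d$. Hence there are none in degree $n+1$.
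\end{proof}

We now see how the obstruction depends on the point $\tau$. Let $\Gamma$ be any group acting on $X$ by $G$-maps, and let $m_d$ be the dimension of the $\Gamma$-coinvariants of the indecomposables of $H^*(X)$ in degree $d$.

\begin{proposition}\label{pro:obstruction}
Let $K$ be a field, let $\tau\in K^r$, and suppose that $(K,\tau)$ has a $(d-1)$-model.
\begin{enumerate}
\item The obstruction $f_d$ does not depend on the model. Its image has dimension at most $m_d$ over $\F$.
\item If $\tau=0$ then $f_d=0$.
\item Let $\OO$ be a valuation ring of $K$ containing the $\tau_i$, and let $\bar\tau$ be the image of $\tau$ in $\kappa^r$. Then $f_d$ takes values in $\OO$. Moreover $(\kappa,\bar\tau)$ has a $(d-1)$-model, whose obstruction is the reduction of $f_d$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply Lemma~\ref{lem:universal} with $F'=F$, with $B$ a second model, and with $\psi$ induced by an element of $\Gamma$. It shows that $\eps$ is independent of the model and is $\Gamma$-invariant. The same then holds for $f_d$, which also kills decomposables by Lemma~\ref{lem:N}.

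(2) Let $S_Z$ be the algebra of Section~\ref{sec:base} for the trivial group in place of $G$. When $\tau=0$, restriction to $Z$ sends each $\eta_i$ to zero, and so defines a filtered map $S\to S_Z$. Any point of $X$ is fixed by $Z$, and gives a map $\psi$ from $F$ to the constant staged algebra $S_Z(\infty)$. By Lemma~\ref{lem:universal} with $B=S_Z$, the functional $\eps$ on $H^*(F_{d-1})$ factors through $\psi$, hence through $H^*(F_d)$. So it kills the image of $\partial$.

(3) Both $\OO$ and $\kappa$ have $0$-models. Suppose that both have $(e-1)$-models, where $e\le d$, and let $A$ be the one over $\OO$. By (1), applied to $K\otimes A$, the obstruction of $A$ is the map $f_e$ of $(K,\tau)$. Apply Lemma~\ref{lem:universal} to the model over $\kappa$, with $\psi$ the identity and $B=\kappa\otimes A$. It shows that the obstruction over $\kappa$ is the reduction of $f_e$. If $e=d$ we are done. If $e<d$ then $f_e=0$, and both models extend by Proposition~\ref{pro:extend}.
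\end{proof}

\begin{remark}\label{rem:descent}
If an extension field of $K$ has a $d$-model at $\tau$, then so does $K$. Indeed, by part (1), each successive obstruction over $K$ vanishes in the extension field.
\end{remark}

\section{Proofs of Theorems \ref{thm:rank}, \ref{thm:orbit} and \ref{thm:krull}}\label{sec:proofs}

All three theorems follow from the next one.

\begin{theorem}\label{thm:main}
Let $G=(\Z/p)^r$ and $X$ be as in Section~\ref{sec:models}, let $\Gamma$ act on $X$ by $G$-maps, and put $m=\sum_dm_d$. Then the kernel of $\F[t]\to H^*(X_{hG})$ is contained in a prime ideal $\pp$ with $\dim\F[t]/\pp\ge r-m$.
\end{theorem}
\begin{proof}
For any $\F[t]$-algebra we take $\tau_i$ to be the image of $t_i$. We construct primes $\pp_d\subseteq(t_1,\dots,t_r)$ such that
\[ \dim\F[t]/\pp_d\ge r-(m_1+\cdots+m_d) \]
and the fraction field of $\F[t]/\pp_d$ has a $d$-model. Start with $\pp_0=0$.

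Given $\pp_{d-1}$, let $\mathcal R=\F[t]/\pp_{d-1}$ and let $K$ be its fraction field. By Proposition~\ref{pro:obstruction}(1), the image of $f_d$ is spanned over $\F$ by elements $y_1,\dots,y_{m_d}\in K$. By part (3) they lie in every valuation ring of $K$ containing $\mathcal R$. They are therefore integral over $\mathcal R$, and the domain $\mathcal R'=\mathcal R[y_1,\dots,y_{m_d}]$ is finite over $\mathcal R$.

Choose a maximal ideal $\nn$ of $\mathcal R'$ lying over $(t_1,\dots,t_r)$, and a valuation ring of $K$ dominating $\mathcal R'_\nn$. In its residue field $\tau=0$. Parts (2) and (3) then show that every $y_i$ lies in $\nn$. Let $\qq\subseteq\nn$ be a prime minimal over $(y_1,\dots,y_{m_d})$. By Krull's theorem $\qq$ has height at most $m_d$, so $\dim\mathcal R'/\qq\ge\dim\mathcal R-m_d$. Let $\pp_d$ be the contraction of $\qq$ to $\F[t]$. It has the required dimension, since $\mathcal R'/\qq$ is finite over $\F[t]/\pp_d$.

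Now take a valuation ring of $K$ dominating $\mathcal R'_\qq$. By part (3), its residue field has a $(d-1)$-model with zero obstruction, and hence a $d$-model. This field extends the fraction field of $\F[t]/\pp_d$. Remark~\ref{rem:descent} completes the induction.

Finally let $d$ be the top degree of $H^*(X)$ and put $\pp=\pp_d$. A homogeneous $h\in\F[t]$ which vanishes in $H^*(X_{hG})$ vanishes in $H^*(F_d)$. Applying $\eps_{A_d}$ and using~\eqref{eq:eps} gives $h(\tau)^p=0$ in the fraction field of $\F[t]/\pp$. So $h\in\pp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Let $r$ be the rank of $G$. Let $M$ be the module of indecomposables of $H^*(X;\Z_{(p)})$, a lattice of rank $k$, and let $G_0$ be the kernel of the action of $G$ on $M$. An element of $G_0$ acts on the torsion-free module $H^*(X;\Z_{(p)})$ unipotently and with finite order, hence trivially. So $G_0$ acts trivially on $H^*(X;\F)=H^*(X;\Z_{(p)})/p$.

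Filter $M$ by $G$-sublattices whose successive quotients are torsion-free and rationally irreducible. Each quotient is either trivial of rank one, or free of rank one over the discrete valuation ring $\Z_{(p)}[\zeta_p]$, with $G$ acting through a nontrivial character. Let $n$ be the number of quotients of the second type. Their characters separate the elements of $G/G_0$, so $G_0$ has rank at least $r-n$. Every quotient is a cyclic $G$-module, and therefore
\[ \dim(M/pM)_G\le \bigl(k-(p-1)n\bigr)+n\le k-n. \]
Apply Theorem~\ref{thm:main} to $G_0$, with $\Gamma=G$. We obtain a prime $\pp$ in the polynomial part of $H^*(\B G_0)$, of dimension at least $(r-n)-(k-n)=r-k$, which contains every element that vanishes in $H^*(X_{hG_0})$.

A polynomial class that restricts to zero on every isotropy group of $G_0$ is nilpotent in $H^*(X_{hG_0})$, by induction over the finitely many skeleta of $X$. So $\pp$ contains the intersection of the kernels of these finitely many restriction maps, and hence contains one of them. The corresponding isotropy group has rank at least $r-k$.
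\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Every orbit has $p^r$ points, so Theorem~\ref{thm:orbit} gives $r\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:krull}]
Let $G_0\le G$ be an elementary abelian subgroup of rank $r$. The pullback $Y_0$ of $Y$ to $\B G_0$ is the Borel construction of a $G_0$-space equivalent to $X$. By Theorem~\ref{thm:main} with $\Gamma$ trivial, the image of $H^*(\B G_0)$ in $H^*(Y_0)$ has dimension at least $r-k$. The ring $H^*(\B G_0)$ is a finite module over $H^*(\B G)$ by~\cite[Corollary 2.4]{Quillen}. So the image of $H^*(\B G)$ in $H^*(Y_0)$ also has dimension at least $r-k$, and it is a quotient of the image in $H^*(Y)$. If $k<r$, no power of the augmentation ideal kills $1\in H^*(Y)$. Hence $\chains^*(Y;\F)$ is not $\tc$-cellular.
\end{proof}

\begin{remark}
The inequality $p>4c$ is needed for~\eqref{eq:size}. Each new degree of generators may lower an index by $\gamma=2/(p-1)$, and all odd generators must keep index at least $\frac12$. The argument gives no indication that the theorems fail at smaller primes.
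\end{remark}

\section{Application: actions on Lie groups and Stiefel manifolds}\label{sec:application}

The \emph{free $p$-rank} of a space is the largest $r$ such that $(\Z/p)^r$ acts freely and cellularly on a finite-dimensional complex of the same homotopy type. Theorem~\ref{thm:orbit} depends only on the cohomology ring, so it determines this number for other families of elliptic spaces.

\begin{theorem}
Let $H$ be a compact connected Lie group of rank $\ell\ge1$ with no $p$-torsion in its integral cohomology, and let $p>4\ell$. Then for every $m\ge1$ the free $p$-rank of $H^m$ is $m\ell$.
\end{theorem}
\begin{proof}
By the theorem of Hopf and Borel, $H^*(H;\Z_{(p)})$ is exterior on $\ell$ odd generators. So the cohomology of $H^m$ is exterior on $m\ell$ generators which lie in at most $\ell$ degrees. Theorem~\ref{thm:orbit} gives the upper bound. It is attained by the elements of order dividing $p$ in a maximal torus, acting by translation.
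\end{proof}

\begin{example}
Let $X$ be any finite product of complex Stiefel manifolds $V_{m_i}(\mathbb C^{n_i})$ with all $n_i\le n$. Its integral cohomology is exterior on $\sum m_i$ generators of odd degree at most $2n-1$. The product of the groups $U(m_i)$ acts freely on $X$. Hence the free $p$-rank of $X$ is $\sum m_i$ for every $p>4n$, whatever the number of factors.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB} A. Adem and W. Browder, \emph{The free rank of symmetry of $(S^n)^k$}, Invent. Math. \textbf{92} (1988), 431--440.

\bibitem{AH} C. Allday and S. Halperin, \emph{Lie group actions on spaces of finite rank}, Quart. J. Math. Oxford (2) \textbf{29} (1978), 63--76.

\bibitem{Basterra} M. Basterra, \emph{Andr\'e--Quillen cohomology of commutative $S$-algebras}, J. Pure Appl. Algebra \textbf{144} (1999), 111--143.

\bibitem{Carlson} J. F. Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra \textbf{85} (1983), 104--143.

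\bibitem{Carlsson} G. Carlsson, \emph{On the rank of abelian groups acting freely on $(S^n)^k$}, Invent. Math. \textbf{69} (1982), 393--400.

\bibitem{Greenlees} J. P. C. Greenlees, \emph{Commutative algebra in group cohomology}, J. Pure Appl. Algebra \textbf{98} (1995), 151--162.

\bibitem{Hanke} B. Hanke, \emph{The stable free rank of symmetry of products of spheres}, Invent. Math. \textbf{178} (2009), 265--298.

\bibitem{Heller} A. Heller, \emph{A note on spaces with operators}, Illinois J. Math. \textbf{3} (1959), 98--100.

\bibitem{Lurie} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{OY} O. B. Okutan and E. Yal\c{c}{\i}n, \emph{Free actions on products of spheres at high dimensions}, Algebr. Geom. Topol. \textbf{13} (2013), 2087--2099.

\bibitem{Quillen} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. (2) \textbf{94} (1971), 549--572.

\bibitem{Shamir} S. Shamir, \emph{A colocalization spectral sequence}, arXiv preprint, 2009.

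\bibitem{VdB} K. VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\end{thebibliography}

\end{document}
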